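# Modularity of special cycles of every codimension on toroidal compactifications of orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of the closures of special cycles of any codimension, in the Chow group of a toroidal compactification of an orthogonal Shimura variety, is a mock Siegel modular form. Its completion is canonical, explicit, and supported on the boundary. We deduce Kudla's conjecture that finitely many boundary cycles, with rational multiplicities, correct the series to a holomorphic Siegel modular form.

## 1. Introduction

Hirzebruch and Zagier [HZ] made the special curves on a Hilbert modular surface modular by adding boundary curves to them. The spectacle cycles of Funke and Millson [FM] do the same for modular symbols. Both are instances of a general problem: to extend Kudla–Millson theory [KM] across the boundary. We solve it for toroidal compactifications of orthogonal Shimura varieties.

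### Notation

Let $V$ be a rational quadratic space of signature $(n,2)$ with $n\ge3$, and put $\kappa=1+n/2$. For $x\in V^g$ put $Q(x)=\frac12((x_i,x_j))$. Let $\mathbb D$ be a component of
$$\{[\mathbf z]\in\mathbb P(V_{\mathbb C}):(\mathbf z,\mathbf z)=0,\ (\mathbf z,\bar{\mathbf z})<0\}.$$
Let $\Gamma\subset SO(V)$ be a neat arithmetic group preserving $\mathbb D$, and put $X=\Gamma\backslash\mathbb D$.

Let $\bar X$ be the toroidal compactification defined by a cone decomposition $\Sigma$, and let $\mathcal L$ be the canonical extension of the tautological line bundle. Call $\Sigma$ *good* if it is smooth and projective, and in each cone at most one ray is isotropic and no two rays are $\Gamma$-equivalent. Every $\Sigma$ has a good refinement: subdivide a smooth projective refinement barycentrically. Decompositions are good unless stated otherwise.

Let $S_g$ be the space of $\Gamma$-invariant Schwartz functions on $V(\mathbb A_f)^g$. For $\varphi\in S_g$ and $T\in\mathrm{Sym}_g(\mathbb Q)$, put
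$$\bar Z(T,\varphi)=c_1(\mathcal L^\vee)^{g-\operatorname{rk}T}\cdot\sum_x\varphi(x)\,[\overline{\Gamma_x\backslash\mathbb D_x}]\in \mathrm{CH}^g(\bar X)_{\mathbb C}.$$
Here $\mathbb D_x=\mathbb D\cap x^\perp$, and $x$ runs over the $\Gamma$-orbits of tuples with $Q(x)=T$ whose span is positive definite.

Let $\mathrm{Mp}_{2g}(\mathbb Q)$ be the preimage of $\mathrm{Sp}_{2g}(\mathbb Q)$ in the real metaplectic group, with automorphy factor $j(\gamma,\tau)$ of weight $1/2$. It acts on $S_g$ by the Weil representation, normalized by
$$(\mathsf n(\mathsf b)\varphi)(x)=e^{-2\pi i\operatorname{tr}\mathsf bQ(x)}\varphi(x),\qquad(\mathsf m(\mathsf a)\varphi)(x)=(\det\mathsf a)^{-\kappa}\varphi(x\mathsf a)\quad(\det \mathsf a>0).$$
A function $F(\tau,\varphi)$ on the Siegel half-space $\mathbb H_g$, linear in $\varphi$, is *modular* if $F(\gamma\tau,\gamma\varphi)=j(\gamma,\tau)^{2\kappa}F(\tau,\varphi)$ for all $\gamma\in \mathrm{Mp}_{2g}(\mathbb Q)$. Write $y=\operatorname{Im}\tau$ and $q^T=e^{2\pi i\operatorname{tr}T\tau}$.

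### Results

Formulas (4.2) and (4.3) below define boundary classes $R(T,y,\varphi)$. At the zero-dimensional cusps they are Gaussian integrals over the hyperbolic simplices of $\Sigma$. At the one-dimensional cusps they are coefficients of positive definite theta series. Put
$$\widehat Z(T,y,\varphi)=\bar Z(T,\varphi)+R(T,y,\varphi).$$

**Theorem A.** *Let $1\le g\le n$.*

1. *There is a finite-dimensional subspace $\mathfrak B\subset\mathrm{CH}^g(\bar X)_{\mathbb Q}$, spanned by boundary cycles, such that every $R(T,y,\varphi)$ lies in $\mathfrak B_{\mathbb C}$. Moreover $R(T,ty,\varphi)\to0$ as $t\to\infty$.*
2. *The series*
$$\widehat\Theta_g(\tau,\varphi)=\sum_T\widehat Z(T,y,\varphi)\,q^T$$
*converges absolutely to a smooth function with values in a finite-dimensional subspace of $\mathrm{CH}^g(\bar X)_{\mathbb C}$, and it is modular.*
3. *The classes $\widehat Z$ are compatible with pushforward under refinement of $\Sigma$ and, up to the degree, under change of level.*

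**Theorem B (Kudla's conjecture).** *There are finitely many boundary cycles $Y_i$ of codimension $g$, and linear forms $a_i(T,\cdot)$ taking rational values on rational-valued $\varphi$, such that*
$$\sum_{T\ge0}\Big(\bar Z(T,\varphi)+\sum_ia_i(T,\varphi)[Y_i]\Big)q^T$$
*is a holomorphic Siegel modular form of weight $1+n/2$ with values in $\mathrm{CH}^g(\bar X)_{\mathbb C}$.*

By pushforward, both theorems extend to every arithmetic group and every toroidal compactification, with $\mathrm{CH}_{n-g}$ in place of $\mathrm{CH}^g$. The completion in Theorem A is canonical. The holomorphic correction in Theorem B is unique only up to a boundary-valued holomorphic modular form.

For any map $f$ from a $g$-dimensional projective variety to $\bar X$, Theorem A shows that the Noether–Lefschetz numbers $\deg f^*\bar Z(T,\varphi)$ form a mock Siegel modular form with an explicit completion. This covers degenerating families of polarized K3 surfaces over higher-dimensional bases.

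### Previous results

On the open variety $X$, modularity is due to Kudla–Millson [KM] in cohomology. In Chow groups it is due to Borcherds [Bo2], Zhang [Zh] and Bruinier–Raum [BR].

The problem on $\bar X$ is [Ku, Problem 3]. Theorem B is its precise form in [GT2, Conjecture 2.2], where it is recorded as open. Two cases were known.

- For **divisors**, Bruinier–Zemel [BZ] found a holomorphic correction. Engel–Greer–Tayou [EGT] and García [Ga] proved mock modularity.
- For **zero-cycles**, Bruinier–Rosu–Zemel [BRZ] proved modularity after projecting to degree zero. They expected the degrees to be mock modular, which follows from Theorem A. We do not address their further expectation that the completion is an Eisenstein series.

These are the only codimensions that occur for $n\le2$. For unitary Shimura varieties, which have only isolated cusps, Greer–Tayou [GT1] proved an analogue in cohomology up to the middle codimension. Further unitary results are announced in [Ho].

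### Method

We regard the completed special divisors as b-divisors, that is, as divisors on all toroidal compactifications at once. The key result, Theorem 6.1, says that their products are the classes $\widehat Z(T,y,\varphi)$ for diagonal $y$. Modularity in genus one then gives invariance under the Jacobi group on a dense subset of $\mathbb H_g$. It also gives a recursion which proves convergence.

The link between toroidal b-divisors, Jacobi forms and Monge–Ampère measures comes from [BKK, BB]. The use of the Jacobi group goes back to [Zh]. The recursion is an inhomogeneous version of Pollack's automatic convergence argument [Po]. The only modularity theorem for cycles that we use is Borcherds' theorem for divisors on $X$.

## 2. The boundary

### 2.1 Charts

We recall the description in [AMRT]; see also [BZ, EGT]. Let $I=\mathbb Q\mathsf e$ be an isotropic line and let $K=I^\perp/I$, of signature $(n-1,1)$. Choose an isotropic $\mathsf e'$ with $(\mathsf e,\mathsf e')=1$, and identify $K$ with $\{\mathsf e,\mathsf e'\}^\perp$. The formula $\mathbf z=\mathsf e'+z-Q(z)\mathsf e$ identifies $\mathbb D$ with $\{z\in K_{\mathbb C}:\operatorname{Im}z\in C_I\}$, where $C_I$ is a component of the negative cone. Put $r(\omega)=\sqrt{-(\omega,\omega)}$.

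The translations in $\Gamma$ form a lattice $N_I\subset K$. The decomposition $\Sigma$ gives a fan $\Sigma_I$ on the union of $C_I$ and its rational isotropic rays. Near its boundary, $\bar X$ is locally isomorphic to open subsets of the toric varieties of $(N_I,\Sigma_I)$. In these charts $\mathbf z$ trivializes $\mathcal L$, and $r(\operatorname{Im}z)\to\infty$ at the boundary.

There are two kinds of nonzero cones.

- A cone $\sigma$ meeting $C_I$ is called *toric*. Its closed stratum $V_\sigma$ is the smooth complete toric variety given by the star of $\sigma$.
- An isotropic ray, with primitive generator $\varepsilon=\varepsilon_J\in N_I$, corresponds to an isotropic plane $J\supset I$. It gives a boundary divisor $\iota_J:B_J\to\bar X$. The space $W_J=J^\perp/J$ is positive definite.

The cone complex of $\bar X$ is obtained by gluing the fans along the isotropic rays and dividing by $\Gamma$. Sums over $\sigma$ or $J$ are over $\Gamma$-orbits.

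For $\lambda\in K^g$ and $x\in W_J^g$ put
$$\varphi_I(\lambda)=\int_{I(\mathbb A_f)^g}\varphi(\lambda+u)\,du,\qquad\varphi_J(x)=\int_{J(\mathbb A_f)^g}\varphi(x+u)\,du,$$
where $\hat{\mathbb Z}\mathsf e$ and $\hat{\mathbb Z}\mathsf e+\hat{\mathbb Z}\varepsilon$ have volume one. The map $\varphi\mapsto\varphi_I$ intertwines the Weil representations of $V$ and $K$.

### 2.2 Hyperbolic simplices

The hyperboloid $r=1$ carries the hyperbolic metric $\mathfrak g$. A toric cone $\sigma$ of dimension $d+1$ cuts out a geodesic $d$-simplex $\Delta_\sigma$. For $\lambda\in K$ put $\mu=(\lambda,\omega)$, a function on the hyperboloid. The majorant at $\omega$ is $\|\lambda\|_\omega^2=(\lambda,\lambda)+2\mu^2$.

If $\sigma$ has no isotropic ray, then $\Delta_\sigma$ is compact, and we put $s=1$ on it.

Otherwise let $\varepsilon$ generate the isotropic ray, and put
$$b(\omega)=-(\varepsilon,\omega),\qquad h=r^2/2b.$$
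Then $h(\omega+a\varepsilon)=h(\omega)+a$. Choose a rational isotropic $\varepsilon'$ with $(\varepsilon,\varepsilon')=-1$. On the slice $b=1$ write $\omega=a\varepsilon+v+\varepsilon'$ with $v\in W_{J,\mathbb R}$, and put $s^2=2a-|v|^2$. Then $\mathfrak g=(|dv|^2+ds^2)/s^2$. On $\Delta_\sigma$, the coordinate $s$ is bounded away from zero, and $v$ ranges over a compact simplex of dimension $d-1$.

For $\lambda=k\varepsilon+x+l\varepsilon'$ put $k'=k-(x,v)+l|v|^2/2$. Then
$$\mu=-\frac{k'}s-\frac{ls}2,\qquad\|\lambda\|_\omega^2=|x-lv|^2+\frac{2k'^2}{s^2}+\frac{l^2s^2}2.\tag{2.1}$$

We use the commutative algebra $\bigoplus_k\Lambda^kT^*\otimes\Lambda^kT^*$ of double forms on $\Delta_\sigma$. A symmetric bilinear form $A$ has degree one, and $A^d=d!\det(A)\,\mathrm{vol}^{\otimes2}$. For a one-form $\alpha$, the element $\alpha\otimes\alpha$ has square zero. For $\Omega$ of degree $d$ define
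$$\int_\sigma\Omega=c_\sigma\int_{\Delta_\sigma}\frac{\Omega}{\mathrm{vol}^{\otimes2}}\,d\mathrm{vol},\qquad c_\sigma=|\det((\omega_i,\omega_j))|^{1/2},$$
where the $\omega_i$ are the primitive generators of $\sigma$.

### 2.3 Closures of special divisors

For a function $f$ that is linear on cones, let $[f]$ be the boundary divisor whose multiplicities are the values of $f$ on the primitive generators.

Fix $\varphi\in S_1$ and $m>0$. A *wall* is a hyperplane $\lambda^\perp$, where $\lambda\in K$ is the image of some $x\in I^\perp\cap\operatorname{supp}\varphi$ with $Q(x)=m$. At a point of a wall, $\mu=0$ and $\|\lambda\|^2_\omega=2m$. By compactness or by (2.1), only finitely many walls meet a given $\sigma\cap C_I$. So $\Sigma$ has a good refinement *adapted* to $(m,\varphi)$, meaning that no such $\lambda$ changes sign on a cone.

Fix a generic $\omega_0\in C_I$ and put
$$\psi^0_m(\omega)=\tfrac12\sum_{Q(\lambda)=m}\varphi_I(\lambda)\big(|(\lambda,\omega)|-\operatorname{sgn}(\lambda,\omega_0)(\lambda,\omega)\big).$$
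The sum is finite on each cone. Changing $\omega_0$ adds a linear function. The same formula gives $\psi^0_m=0$ for $m\le0$. Let $\psi^0_{m,\Sigma}$ be the function that is linear on cones and agrees with $\psi^0_m$ on the rays.

**Lemma 2.1.**

1. *On each toric stratum, $\bar Z(m,\varphi)$ restricts to the toric class $[\psi^0_{m,\Sigma}]$. For a refinement $\pi:\bar X'\to\bar X$,*
$$\bar Z'(m,\varphi)=\pi^*\bar Z(m,\varphi)+[\psi^0_{m,\Sigma'}-\psi^0_{m,\Sigma}].$$
2. *Suppose $\Sigma$ is adapted to $(m_i,\varphi_i)$ for $1\le i\le g$. Then all intersections of local branches of these divisors are smooth and transverse to the boundary strata, and*
$$\prod_i\bar Z(m_i,\varphi_i)=\sum_{\operatorname{diag}T=(m_i)}\bar Z(T,\textstyle\bigotimes_i\varphi_i).$$

*Proof.* If $(x,\mathsf e)\ne0$, then $\mathbb D_x$ has equation $Q(z-z_0)=m/(x,\mathsf e)^2$ with $z_0$ real. Thus $r(\operatorname{Im}z)^2\le2m/(x,\mathsf e)^2$ on $\mathbb D_x$, and these divisors stay away from the boundary of the chart.

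For $x=\lambda+u\mathsf e$ the equation is $(\lambda,z)+u=0$. Write $\lambda=c\chi$ with $\chi\in N_I^\vee$ primitive and $c>0$. We obtain translates $\{e^{2\pi i\chi(z)}=\zeta\}$ of a subtorus, of total multiplicity $c\,\varphi_I(\lambda)$. The divisor of $e^{2\pi i\chi(z)}-\zeta$ is the closure of the translate plus $[\min(0,\chi)]$. This proves (1).

If $\Sigma$ is adapted, such a closure meets the open stratum of $\sigma$ only when $\lambda\perp\sigma$. It is then given by an affine-linear equation in $z$ modulo $\mathbb C\sigma$. This proves smoothness and transversality. It also shows that each branch has normal bundle $\mathcal L^\vee$, since it is cut out by the section $(x,\cdot)$.

The fibre product of the normalized divisors is therefore the disjoint union of the normalized closures of the $\Gamma_x\backslash\mathbb D_x$ with $x\in V^g$. Its excess bundle is $(\mathcal L^\vee)^{\oplus(g-\operatorname{rk}Q(x))}$. The excess intersection formula gives (2), as it does on the open variety [YZZ]. Factors with $m_i\le0$ are immediate from the definitions. ∎

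## 3. Products of b-divisors

Let $Y$ be a smooth projective variety with a simple normal crossing divisor and cone complex $\Sigma$. We shall take $Y=\bar X$ or $Y=B_J$. Identify each cone $\sigma$ with an orthant, with coordinates $u_i$, and put $u_\sigma=\prod u_i$.

We use the following facts [Br2, MPS]. There is a ring homomorphism $P\mapsto[P]$ from piecewise polynomial functions on $\Sigma$ to $\mathrm{CH}^*(Y)_{\mathbb R}$, extending $f\mapsto[f]$. For a smooth subdivision $\pi:Y'\to Y$ one has $\pi_*[P]=[\pi_*P]$, where
$$(\pi_*P)|_\sigma=u_\sigma\sum_{\sigma'\subset\sigma,\ \dim\sigma'=\dim\sigma}P|_{\sigma'}/u_{\sigma'}.$$

Call a function on $\Sigma$ *tame* if on each cone it is a difference of Lipschitz convex functions, homogeneous of degree one. The infimum of the sum of the Lipschitz constants is a complete norm. Functions that are linear on the cones of a subdivision are tame.

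**Lemma 3.1.** *There is a bounded symmetric multilinear map $E(f_1,\dots,f_k)$ from tame functions to piecewise polynomials of degree $k$, defined cone by cone, with these properties.*

1. *If the $f_i$ are linear on the cones of a smooth subdivision, then $E=\pi_*(f_1\cdots f_k)$.*
2. *If $f_1$ is linear on cones, then $E(f_1,\dots,f_k)=f_1E(f_2,\dots,f_k)$.*
3. *$E$ commutes with pushforward from subdivisions.*
4. *$E$ is continuous under pointwise convergence of uniformly Lipschitz convex functions.*

*Proof.* For $f$ homogeneous, convex and Lipschitz on $\sigma=\mathbb R^N_{\ge0}$, put
$$\mathcal K_f=\{\xi:\langle\xi,\cdot\rangle\le f\text{ on }\sigma\},\qquad\mathcal E(f)(u)=u_\sigma\int_{\mathcal K_f}e^{\langle\xi,u\rangle}d\xi.$$
The set $\mathcal K_f$ is the sum of the negative orthant and a compact convex set whose size is bounded by the Lipschitz constant. So the distribution $\partial_1\cdots\partial_N1_{\mathcal K_f}$ is supported in a cube of bounded size. Hence $\mathcal E(f)$ is entire, and its Taylor coefficients are bounded in terms of the Lipschitz constant and continuous in the sense of (4).

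For rational piecewise linear $f$, Brion's formula [Br1] evaluates the integral as $\sum_{\sigma'}e^{f|_{\sigma'}}/u_{\sigma'}$. Thus $\mathcal E(f)=\sum_k\pi_*(f^k)/k!$. In general, define $E$ by polarizing $k!$ times the degree $k$ part of $\mathcal E$.

Multilinearity, compatibility with faces, (2) and (3) hold for rational piecewise linear convex functions. They follow for all convex functions by (4), and extend to differences. ∎

A *b-divisor* is a pair $\mathbf D=(D,f)$ with $D\in\operatorname{Pic}(Y)_{\mathbb R}$ and $f$ tame, modulo the pairs $(-[f],f)$ with $f$ linear on cones. Write $[f]$ for $(0,f)$. A divisor class on a smooth subdivision defines a b-divisor, which we call *Cartier*. Put
$$\langle\mathbf D_1\cdots\mathbf D_k\rangle=\sum_{S\subset\{1,\dots,k\}}[E((f_i)_{i\in S})]\prod_{i\notin S}D_i\in\mathrm{CH}^k(Y)_{\mathbb R}.$$
For Cartier b-divisors this is the pushforward of the ordinary product. We extend scalars to $\mathbb C$ when needed.

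Let $B$ be the boundary divisor of a ray $\varepsilon$. Put $\partial_\varepsilon f(\omega)=\lim_{a\to\infty}(f(\omega+a\varepsilon)-af(\varepsilon))$. After normalizing $f(\varepsilon)=0$, define the restriction $\mathbf D|_B=(D|_B,\partial_\varepsilon f)$.

### A Chern–Weil formula

Now let $Y=\bar X$. For each toric cone $\sigma$ we fix a homogeneous Lipschitz convex function $q_\sigma$. If $\sigma$ has no isotropic ray, take a Euclidean norm. Otherwise take $q_\sigma=|v|^2+1/a$ on the slice $b=1$.

Call a continuous homogeneous function $f$ *regular* if, for each toric cone $\sigma$, it is $C^2$ on $\sigma\cap C_I$ and satisfies $\pm\operatorname{Hess}f\le c\operatorname{Hess}q_\sigma$ there. The least such $c$ is its *Hessian norm*.

A regular function is tame. Indeed, $f+cq_\sigma$ is convex. Along any segment, the variation of its derivative is at most $2c$ times that for $q_\sigma$, so its gradient is bounded. The tame norm is therefore bounded by a constant times the sum of the Hessian norm and the absolute values on the ray generators.

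Call $\mathbf D=(D,f)$ *smooth* if $f$ is regular and, for each $I$, there is a $C^2$ function $\psi$ on $C_I$, called a *potential*, such that:

- $\psi-f$ is linear on cones;
- $D$ restricts on each toric stratum to the toric class $[\psi-f]$.

**Lemma 3.2.** *Let $f_0$ be regular, and let $\mathbf D_1,\dots,\mathbf D_d$ be smooth, with potentials $\psi_i$. Then*
$$\Big\langle[f_0]\prod_i\mathbf D_i\Big\rangle=\sum_{\substack{\sigma\text{ toric}\\\dim\sigma=d+1}}[V_\sigma]\int_\sigma f_0\prod_i\operatorname{Hess}\psi_i+\sum_Jf_0(\varepsilon_J)\,\iota_{J*}\Big\langle\prod_i\mathbf D_i|_{B_J}\Big\rangle.$$

*Proof.* First work on one cone $\sigma$. Let $f$ and $f_0$ be convex and regular, with $f_0>0$ away from the origin, and put $f_\delta=f+\delta f_0$. The function
$$\delta(\xi)=\max_\omega\frac{\langle\xi,\omega\rangle-f(\omega)}{f_0(\omega)}$$
has sublevel sets $\mathcal K_{f_\delta}$. It is convex, hence differentiable almost everywhere. Where it is differentiable, the maximizing ray is unique.

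A point $\omega$ in the relative interior of a toric face $\rho$ is a maximizer, with value $\delta$, exactly when
$$\xi=\nabla f_\delta(\omega)-\sum_{i\notin\rho}w_i\,du_i,\qquad w_i\ge0.$$
Compute the Jacobian of this parametrization using $\omega$ and an orthonormal frame of $T_\omega\Delta_\rho$. Since the Hessian annihilates $\omega$, the Jacobian is $c_\rho f_0\det(\operatorname{Hess}f_\delta|_{T\Delta_\rho})$.

The isotropic ray, if there is one, is a maximizer exactly when $\langle\xi,\varepsilon\rangle=f_\delta(\varepsilon)$ and the other coordinates of $\xi$ lie in $\mathcal K_{\partial_\varepsilon f_\delta}$. Here $\partial_\varepsilon f_\delta$ is restricted to the opposite face.

Apply the area formula to $\mathcal K_{f_\delta}\setminus\mathcal K_f$ and integrate out the $w_i$. In each degree in $u$ the result is polynomial in $\delta$. Its linear term is
$$\begin{aligned}\frac d{d\delta}\mathcal E(f_\delta)\Big|_{0}={}&\sum_{\rho\text{ toric}}u_\rho\int_\rho f_0\,e^{\langle\nabla f(\omega),u\rangle}\frac{(\operatorname{Hess}f)^{\dim\rho-1}}{(\dim\rho-1)!}\\&+f_0(\varepsilon)\,u_\varepsilon e^{f(\varepsilon)u_\varepsilon}\mathcal E(\partial_\varepsilon f).\end{aligned}$$
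Take homogeneous parts and polarize. By linearity the resulting formula holds for all regular functions.

Now insert $\mathbf D_i=(D_i,f_i)$. The isotropic rays give the second sum in the lemma. A toric cone $\rho$ contributes the pushforward from $V_\rho$ of
$$\sum_{|S|=\dim\rho-1}\int_\rho f_0\prod_{i\in S}\operatorname{Hess}f_i\prod_{i\notin S}\big(D_i+[\nabla f_i(\omega)]\big)\big|_{V_\rho}.$$
Here $\nabla f_i(\omega)$ is the piecewise linear function on the star of $\rho$ obtained by differentiating in each adjacent cone. By smoothness, each factor with $i\notin S$ equals $[\nabla\psi_i(\omega)]$. This is the toric class of a globally linear function, so it is zero. Only the cones of dimension $d+1$ remain. ∎

## 4. The completed cycles

### 4.1 Classes at the one-dimensional cusps

The function $h$ of §2.2 is tame on the star of $\varepsilon_J$. Put $\mathbf h_J=[h]|_{B_J}$.

Fix a $\Gamma$-stable lattice $L\subset V$ and put $\Lambda=L\cap J$. For $I\subset J$, choose a basis $j_1=c_1\mathsf e$, $j_2\equiv-c_2\varepsilon\pmod I$ of $\Lambda$, with $c_1,c_2>0$. The closure of $\Lambda$ in $J(\mathbb A_f)$ has volume $v_\Lambda=1/(c_1c_2)$.

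Let $x\in J^\perp$ have images $\lambda\in K$ and $\bar x\in W_J$. Assume that $x+\Lambda$ is stable under the stabilizer $\Gamma_J$. This holds for $x\in L$, because the neat group $\Gamma_J$ acts trivially on $W_J$.

Let $Z_x$ be the Cartier b-divisor on $B_J$ cut out, on an adapted subdivision, by the branches $\mathbb D_{x'}$ with $x'\in x+\Lambda$. For $x\in J\setminus\Lambda$ it is zero. For $x\in\Lambda$ put $Z_x=\mathcal L^\vee|_{B_J}$. Finally put
$$\beta_x(\omega)=\frac{c_2b}{2c_1}\,\mathbb B_2\Big(\frac{(\lambda,\omega)}{c_2b}\Big),$$
where $\mathbb B_2$ is the periodic second Bernoulli function.

**Lemma 4.1.** *There is a unique linear map $\theta_J$ from $\operatorname{Sym}^2W_J$ to b-divisors on $B_J$ such that*
$$v_\Lambda\,\theta_J(\bar x^2)=Z_x+[\beta_x]$$
*for all such $x$. Any product $\langle\cdots\rangle$ containing the same factor $\theta_J(\bar x^2)$ twice is zero.*

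*Proof.* Put $\tau_J=(j_2,\mathbf z)/(j_1,\mathbf z)$ and $\zeta_x=(x,\mathbf z)/(j_1,\mathbf z)$. For $x\in\Lambda$, a power of the section $\eta(\tau_J)^2/(j_1,\mathbf z)$ of $\mathcal L$ shows that $Z_x+[\beta_x]=0$.

For $x\notin\Lambda$ consider the Néron function
$$\nu_x=\log\Big|\frac{\vartheta(\tau_J,\zeta_x)}{\eta(\tau_J)}\Big|-\pi\frac{(\operatorname{Im}\zeta_x)^2}{\operatorname{Im}\tau_J},$$
where $\vartheta$ is the odd Jacobi theta function. It depends only on the coset $x+\Lambda$ and not on the basis of $\Lambda$, so it is $\Gamma_J$-invariant. Its logarithmic singularity is along $Z_x$. For generic $z$, the product expansion of $\vartheta$ gives $\nu_x(z+it\omega)=-2\pi t\beta_x(\omega)+O(1)$.

Suppose $\sum n_i\bar x_i^2=0$ with $n_i\in\mathbb Z$ and $x_i\notin\Lambda$. Then $\sum n_ix_i^2=j_1w_1+j_2w_2$ for some $w_1,w_2\in J^\perp$. Hence
$$\sum n_i\nu_{x_i}=\log|F|,\qquad F=e^{\pi i\zeta_{w_2}}\prod_i\big(\vartheta(\tau_J,\zeta_{x_i})/\eta(\tau_J)\big)^{n_i}.$$
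For $\gamma\in\Gamma_J$, the function $\gamma^*F/F$ has modulus one, so it is constant. By the transformation laws of $\vartheta$ and $\eta$, it is a root of unity times $e^{\pi iu}$, where $u$ is a rational function defined over $\mathbb Q$. Thus $u$ is a rational constant.

Since $\Gamma_J$ is finitely generated, a power of $F$ descends to $B_J$. It is meromorphic along the boundary by the product expansions. Its divisor gives $\sum n_i(Z_{x_i}+[\beta_{x_i}])=0$. The squares $\bar x^2$ span $\operatorname{Sym}^2W_J$, so $\theta_J$ exists and is unique.

The functions $\xi^2-N^{-2}\mathbb B_2(N\xi)$ are convex, locally uniformly Lipschitz, and converge to $\xi^2$. Therefore
$$N^{-2}Z_{Nx}\longrightarrow v_\Lambda\theta_J(\bar x^2)$$
in the sense of Lemma 3.1(4). For $\bar x\ne0$, the effective divisors $Z_{Nx}$ and $Z_{2Nx}-Z_{Nx}$ are preimages of disjoint sets of torsion points. Their closures on an adapted subdivision are disjoint, by the transversality in Lemma 2.1. So every product containing both is zero. Divide by $N^4$ and let $N\to\infty$. ∎

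Replacing $L$ by $NL$ does not change $\theta_J$. Neither does any other change of $L$, by the distribution relation for $\nu_x$, but we use only multiples of $L$.

### 4.2 Definition

For $p\ge d\ge0$ put
$$P_{p,d}(A,B)=\sum_{k=0}^d\binom{p-k}{d-k}\frac{A^kB^{d-k}}{k!}.$$
If $A_1,\dots,A_p$ are elements of square zero in a commutative algebra, then
$$\sum_{|S|=d}\ \prod_{i\in S}(A_i+B)=P_{p,d}\Big(\sum_iA_i,\,B\Big).\tag{4.1}$$

For a tuple $w$ write $y[w]=\sum y_{ij}w_i\otimes w_j$. For $\lambda\in K^p$ put $\mu_i=(\lambda_i,\omega)$, and define a double form on the hyperboloid by
$$\Omega_{p,d}(\lambda,y)=2^{p/2}(\det y)^{-1/2}e^{-2\pi y[\mu]}\,P_{p,d}\Big(y[d\mu],-\frac{\mathfrak g}{4\pi}\Big).$$
Now define
$$\begin{aligned}\Xi(T,y,\varphi)={}&\frac1{8\pi}\sum_{\substack{\sigma\text{ toric}\\\dim\sigma=g}}[V_\sigma]\int_\sigma\ \sum_{\substack{\lambda\in K^g\\Q(\lambda)=T}}\varphi_I(\lambda)\,\Omega_{g,g-1}(\lambda,y)\\&+\frac1{4\pi\det y}\sum_J\sum_{\substack{x\in W_J^g\\Q(x)=T}}\varphi_J(x)\,\iota_{J*}\Big\langle P_{g,g-1}\Big(\theta_J(y[x]),\frac{\mathbf h_J}{4\pi}\Big)\Big\rangle,\end{aligned}\tag{4.2}$$
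$$R(T,y,\varphi)=\int_1^\infty\Xi(T,ty,\varphi)\,\frac{dt}t.\tag{4.3}$$
The sum over $\lambda$ must be taken before the integral over $\sigma$.

There are finitely many orbits of $\sigma$ and $J$, and $\theta_J$ is linear on a finite-dimensional space. So all these classes lie in $\mathfrak B_{\mathbb C}$ for a single finite-dimensional space $\mathfrak B$ spanned by boundary cycles.

### 4.3 Convergence

Put $Y=\operatorname{tr}y+\operatorname{tr}y^{-1}$. Below, $A$ is a constant that may change from line to line.

**Lemma 4.2.** *Let $\sigma$ be toric of dimension $d+1$, let $p\ge d$, and let $\varphi\in S_p$. For $t\ge1$,*
$$\sum_Te^{-2\pi\operatorname{tr}Ty}\int_\sigma\Big(1+\frac s{\sqrt t}\Big)\Big|\sum_{Q(\lambda)=T}\varphi_I(\lambda)\Omega_{p,d}(\lambda,ty)\Big|\ll_\varphi Y^At^{(d-p)/2}\log(2t).$$

*Proof.* The case $p=0$ is trivial if we put $Y=1$. Let $\lambda^\perp$ be the component of $\lambda$ orthogonal to $\omega$, and put $\mathcal N=|\lambda^\perp|^2+t|\mu|^2\ge\|\lambda\|_\omega^2$. Then $|d\mu|^2\le\mathcal N$ and
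$$e^{-2\pi\operatorname{tr}Q(\lambda)y-2\pi ty[\mu]}\le e^{-\pi\mathcal N/Y}.$$
The polynomial factor in $\Omega_{p,d}$ is a linear combination of the elementary symmetric functions of the eigenvalues of $ty[d\mu]$. So it is $\ll Y^A\sum_{|S|\le d}t^{|S|}|d\mu_S|^2$, where $d\mu_S=\bigwedge_{i\in S}d\mu_i$. With $c=\pi/(3Y)$ we obtain
$$e^{-2\pi\operatorname{tr}Q(\lambda)y}|\Omega_{p,d}(\lambda,ty)|\ll Y^At^{-p/2}e^{-c\mathcal N}\sum_{|S|\le d}t^{|S|}e^{-ct|\mu_S|^2}|d\mu_S|.$$

Let $U\subset\Delta_\sigma$ have bounded diameter. The regular fibres of $\mu_S$ are affine sections of a hyperboloid, so they have uniformly bounded volume in $U$. By the coarea formula, the integral of the right side over $U$ is
$$\ll Y^At^{(d-p)/2}\sup_Ue^{-c\mathcal N}.$$
This proves the lemma when $\Delta_\sigma$ is compact.

Otherwise take $U_j=\{2^j\le s\le2^{j+1}\}$, and write $\lambda=k\varepsilon+x+l\varepsilon'$ with $k,l\in\mathbb Q^p$. By (2.1),
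$$\sum_{l\ne0}|\varphi_I|\sup_{U_j}e^{-c\mathcal N}\ll Y^A2^{jp}e^{-c'4^j/Y},\qquad\sum_{l=0}|\varphi_I|\sup_{U_j}e^{-c\mathcal N}\ll Y^A\Big(1+\frac{2^j}{\sqrt t}\Big)^p.\tag{4.4}$$
This handles all terms with $l\ne0$. It also handles the terms with $l=0$ on the $O(\log2t)$ regions with $2^j\le\sqrt t$.

It remains to treat $l=0$ and $s\ge\sqrt t$. Here $T=Q(x)$ does not depend on $k$, and
$$\mu=\frac{(x,v)-k}s,\qquad d\mu=\frac{(x,dv)-\mu\,ds}s.$$
Apply Poisson summation in $k$. For $p=1$, a Gaussian integral gives
$$\int_{\mathbb R}\Omega_{1,1}\,d\mu=\frac1{s^2}\Big((x,dv)^2-\frac{|dv|^2}{4\pi y}\Big),\tag{4.5}$$
in which $ds$ has cancelled.

For general $p$, a real linear change of the tuple reduces the zero-frequency term to the case $y=1$. By (4.1), that term is a sum of products of $d$ forms of type (4.5). It vanishes, because $v$ has only $d-1$ dimensions.

In the variable $\sqrt t\mu$, the summand is $t^{-p/2}$ times a Gaussian times a polynomial. That polynomial has degree at most $2(d-1)$ in $\sqrt t\,x$. So the nonzero frequencies contribute
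$$\ll Y^At^{-p/2}(s/\sqrt t)^p\,t^{d-1}(1+|x|)^{2d}e^{-c's^2/(tY)}.$$
Integrate against $(1+s/\sqrt t)s^{-d}\,ds\,dv$ and sum against $e^{-2\pi\operatorname{tr}Q(x)y}$. The result is $O(Y^At^{(d-p-1)/2})$. ∎

The second line of (4.2), evaluated at $ty$, is $O(1/t)$. Thus (4.3) converges, $R(T,ty,\varphi)\to0$ as $t\to\infty$, and
$$\sum_T\|R(T,y,\varphi)\|\,e^{-2\pi\operatorname{tr}Ty}\ll_\varphi Y^A.\tag{4.6}$$
The majorants in the proof depend on $y$ only through $Y$. Differentiation in $\tau$ introduces only factors bounded by polynomials in $\mathcal N$ and $Y$, and it preserves the vanishing of the zero frequency. So $\sum_TR(T,y,\varphi)q^T$ is smooth. In particular, Theorem A(1) holds.

### 4.4 Functoriality

**Lemma 4.3.**

1. *For $\mathsf a\in GL_g(\mathbb Q)$,*
$$\widehat Z(T,\mathsf ay\mathsf a^t,\varphi(\cdot\,\mathsf a))=\widehat Z(\mathsf a^tT\mathsf a,y,\varphi).$$
2. *Let $\Gamma'\subset\Gamma$ have finite index, let $\Sigma'$ refine $\Sigma$, and let $\pi:\bar X'\to\bar X$ be the induced map. Then $\pi_*\widehat Z'=[\Gamma:\Gamma']\,\widehat Z$.*

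*Proof.* Both statements are clear for $\bar Z$.

For (1), the substitution multiplies $\varphi_I$ by $|\det\mathsf a|$ and $\varphi_J$ by $|\det\mathsf a|^2$. These factors cancel the changes in $(\det y)^{-1/2}$ and $(\det y)^{-1}$.

For (2), a toric stratum $V_{\sigma'}$ has nonzero pushforward only if $\sigma'$ lies in a cone $\sigma$ of the same dimension. The corresponding simplices subdivide $\Delta_\sigma$, and $c_{\sigma'}/c_\sigma$ is the ramification index.

Suppose $B'_J\to B_J$ has ramification index $c$, so that $\varepsilon$ is replaced by $c\varepsilon$. Then
$$\varphi'_J=c^g\varphi_J,\qquad\theta'_J=\pi^*\theta_J/c,\qquad\mathbf h'_J=\pi^*\mathbf h_J/c.$$
So the second line of (4.2) also acquires the ramification index as a factor.

The projection formula applies to products of these b-divisors, because they are limits of Cartier ones. For $\theta_J$ this was shown in Lemma 4.1. If $x_i$ is an orthogonal basis of $W_J$, then $\mathbf h_J+\sum\theta_J(x_i^2)/(x_i,x_i)$ has zero Hessian on every cone, so it is Cartier.

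Finally, over each stratum, the sum of ramification index times degree is $[\Gamma:\Gamma']$. ∎

This proves Theorem A(3).

## 5. Genus one

This section lifts the theorem of [EGT, Ga] to b-divisors. The use of toric curves follows [EGT].

Let $p_w(\xi)=(2\pi w)^{-1/2}e^{-\xi^2/2w}$ be the heat kernel. For $\varphi\in S_1$ and $m\in\mathbb Q$ put
$$G_m(\omega;y)=\frac12\sum_{Q(\lambda)=m}\varphi_I(\lambda)\int_0^{r^2/4\pi y}p_w((\lambda,\omega))\,dw,\qquad\psi_m=\psi_m^0+G_m.$$
Up to a linear function, the $\lambda$-term of $\psi_m$ is $\varphi_I(\lambda)$ times the heat evolution of $\frac12|\xi|$, evaluated at $\xi=(\lambda,\omega)$ and time $r^2/4\pi y$. So $\psi_m$ is smooth on $C_I$. Differentiating gives, on the hyperboloid,
$$\begin{aligned}\operatorname{Hess}\psi_m&=\sum_{Q(\lambda)=m}\varphi_I(\lambda)\Omega_{1,1}(\lambda,y),\\-y\partial_yG_m&=\frac1{8\pi}\sum_{Q(\lambda)=m}\varphi_I(\lambda)\Omega_{1,0}(\lambda,y).\end{aligned}\tag{5.1}$$

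Near an isotropic ray, (2.1), Poisson summation and (4.5) give, on the slice $b=1$,
$$\operatorname{Hess}\psi_m=\sum_{x\in W_J,\ Q(x)=m}\varphi_J(x)\Big((x,dv)^2-\frac{|dv|^2}{4\pi y}\Big)+O(e^{-ca}).$$
The errors are summable over $m$ against $e^{-2\pi my}$. Hence the Hessian norms of the $\psi_m$ are summable against $e^{-2\pi my}$. This holds locally uniformly in $y$, and also for the $y$-derivatives.

Next let $\varphi$ be the characteristic function of a coset of $NL$. Every $\varphi$ is a linear combination of such functions. Use Poisson summation for $p_w$ and the expansion $\mathbb B_2(\xi)=\sum_{k\ne0}e^{2\pi ik\xi}/(2\pi^2k^2)$. As $a\to\infty$, we get
$$G_m=\sum_{x+N\Lambda}\Big(\frac{v_{N\Lambda}\,h}{4\pi y}+\beta_{x/N}\Big)+o(1).\tag{5.2}$$
The sum is over the finitely many cosets $x+N\Lambda\subset J^\perp\cap\operatorname{supp}\varphi$ with $Q(x)=m$. So for every $\varphi$, the continuous extension of $G_m$ to the isotropic ray satisfies
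$$G_m(\varepsilon_J;y)=\frac1{4\pi y}\sum_{Q(x)=m}\varphi_J(x).\tag{5.3}$$
This value does not depend on $I\subset J$.

On an adapted decomposition, $G_m$ is therefore a regular function. Define
$$\mathbf Z(m,y,\varphi)=(\bar Z(m,\varphi),\,G_m).$$
By Lemma 2.1(1), on an arbitrary good $\Sigma$ this is the b-divisor $(\bar Z(m,\varphi),\,\psi_m-\psi^0_{m,\Sigma})$. It is smooth, with potential $\psi_m$.

If $\varphi$ is the characteristic function of a $\Gamma$-stable coset of $NL$, then (5.2) and Lemma 4.1 give
$$\mathbf Z(m,y,\varphi)|_{B_J}=\sum_{x\in W_J,\ Q(x)=m}\varphi_J(x)\Big(\theta_J(x^2)+\frac{\mathbf h_J}{4\pi y}\Big).\tag{5.4}$$

**Proposition 5.1.** *The series $\mathbf\Theta(\tau,\varphi)=\sum_m\mathbf Z(m,y,\varphi)q^m$ converges absolutely as a b-divisor, and it is modular.*

*Proof.* By Borcherds' theorem [Bo2], completed by [McG], the restriction of the series to $X$ is a holomorphic modular form with values in a finite-dimensional subspace of $\operatorname{Pic}(X)_{\mathbb C}$.

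A class $D\in\operatorname{Pic}(\bar X)_{\mathbb C}$ is determined by $D|_X$ and its degrees on the one-dimensional toric strata. Indeed, if $D|_X=0$, then $D=[f]$ with $f$ linear on cones. If the degrees vanish as well, then $f$ is linear across every cone of codimension one, hence linear on $C_I$. It is invariant under an arithmetic subgroup of $SO(K)$. Since $n\ge3$, the Borel density theorem gives $f=0$.

Write $\mathbf Z(m,y,\varphi)=(D_m,f_m)$ with $f_m$ zero on the rays. The tame norm of $f_m$ is bounded by a constant times the Hessian norm of $\psi_m$. So are the degrees of $D_m$ on toric curves, since these are the jumps of the gradient of $\psi_m-f_m$. The $D_m$ lie in a finite-dimensional space, so the previous paragraph gives absolute convergence.

By (5.1), the Hessian of the sum, evaluated on a tangent vector $\xi$ at $\omega$, is
$$\sqrt{2y}\sum_\lambda\varphi_I(\lambda)\Big((\lambda,\xi)^2-\frac{(\xi,\xi)}{4\pi y}\Big)e^{-2\pi y(\lambda,\omega)^2}q^{Q(\lambda)}.$$
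This is the Siegel theta series of $K$ attached to the polynomial $(\lambda,\xi)^2$. It is modular of weight $\kappa$ by [Bo1, Theorem 4.1].

Consequently $\mathbf\Theta(\gamma\tau,\gamma\varphi)-j(\gamma,\tau)^{2\kappa}\mathbf\Theta(\tau,\varphi)$ is a smooth b-divisor with zero Hessian and zero restriction to $X$. Zero Hessian makes it an ordinary class of degree zero on all toric curves. It therefore vanishes. ∎

## 6. The product formula

**Theorem 6.1.** *Let $\varphi=\bigotimes_i\varphi_i$, where each $\varphi_i$ is the characteristic function of a $\Gamma$-stable coset of $NL$. Let $y=\operatorname{diag}(y_1,\dots,y_g)$. For all $m_1,\dots,m_g\in\mathbb Q$,*
$$\Big\langle\prod_{i=1}^g\mathbf Z(m_i,y_i,\varphi_i)\Big\rangle=\sum_{\operatorname{diag}T=(m_i)}\widehat Z(T,y,\varphi).$$

*Proof.* Both sides commute with pushforward, so we may assume that $\Sigma$ is adapted to all $(m_i,\varphi_i)$. Write
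$$\mathbf Z_i(t)=\mathbf Z(m_i,ty_i,\varphi_i)=\bar Z_i+[G_i(t)],\qquad\Pi(t)=\Big\langle\prod_i\mathbf Z_i(t)\Big\rangle.$$

*The derivative.* By §5, $G_i(t)$ is continuously differentiable in the tame norm, with regular derivative. Thus
$$-t\Pi'(t)=\sum_i\Big\langle[-t\partial_tG_i(t)]\prod_{j\ne i}\mathbf Z_j(t)\Big\rangle.$$
Apply Lemma 3.2. To simplify notation, take $t=1$.

By (5.1), a tuple $\lambda\in K^g$ contributes to the toric integrand $\varphi_I(\lambda)$ times
$$\frac1{8\pi}\sum_i\Omega_{1,0}(\lambda_i,y_i)\prod_{j\ne i}\Omega_{1,1}(\lambda_j,y_j)=\frac1{8\pi}\Omega_{g,g-1}(\lambda,y).$$
The equality is (4.1) with $A_j=y_j\,d\mu_j\otimes d\mu_j$.

By (5.3) and (5.4), a tuple $x\in W_J^g$ contributes $\varphi_J(x)$ times
$$\sum_i\frac1{4\pi y_i}\Big\langle\prod_{j\ne i}\Big(\theta_J(x_j^2)+\frac{\mathbf h_J}{4\pi y_j}\Big)\Big\rangle=\frac1{4\pi\det y}\Big\langle P_{g,g-1}\Big(\theta_J(y[x]),\frac{\mathbf h_J}{4\pi}\Big)\Big\rangle.$$
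This is (4.1) with $A_j=y_j\theta_J(x_j^2)$, which applies by Lemma 4.1. Hence
$$-t\Pi'(t)=\sum_{\operatorname{diag}T=(m_i)}\Xi(T,ty,\varphi).\tag{6.1}$$

*The limit.* We have
$$\Pi(t)-\prod_i\bar Z_i=\sum_i\Big\langle[G_i(t)]\prod_{j<i}\mathbf Z_j(t)\Big\rangle\prod_{j>i}\bar Z_j.$$
Integrate the second formula of (5.1) from $t$ to $\infty$ and use (4.4) with $p=1$. This gives $|G_i(t)|\ll t^{-1/2}(1+s/\sqrt t)$ on every $\Delta_\sigma$.

Apply Lemma 3.2 to each bracket. Its toric terms are $O(t^{-1/2}\log2t)$, by Lemma 4.2 with $p=d=i-1$. Its other terms are $O(1/t)$, by (5.3) and (5.4). So $\Pi(t)\to\prod\bar Z_i$, and this limit equals $\sum_T\bar Z(T,\varphi)$ by Lemma 2.1(2).

Finally, integrate (6.1) against $dt/t$ over $[1,\infty)$. Lemma 4.2 justifies exchanging the integral and the sum over $T$. ∎

Embed $\mathrm{Mp}_2$ in $\mathrm{Mp}_{2g}$ using the last coordinate.

**Corollary 6.2.** *Fix $m_i\in\mathbb Q$ and $y_i>0$ for $i<g$. For $\varphi\in S_g$ and $\tau\in\mathbb H_1$, the series*
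$$\sum_{T:\ T_{ii}=m_i\ (i<g)}\widehat Z\big(T,\operatorname{diag}(y_1,\dots,y_{g-1},\operatorname{Im}\tau),\varphi\big)\,e^{2\pi iT_{gg}\tau},$$
*ordered by $T_{gg}$, converges and is modular for $\mathrm{Mp}_2(\mathbb Q)$.*

*Proof.* Write $\varphi$ as a linear combination of tensor products of characteristic functions of cosets, and pass to a subgroup of $\Gamma$ that fixes these cosets. Apply Theorem 6.1, Proposition 5.1 and the boundedness of $E$. Then push forward by Lemma 4.3(2). ∎

## 7. Proof of the main theorems

Fix a linear functional $\ell$ on $\mathrm{CH}^g(\bar X)_{\mathbb C}$, and put $z(T,\varphi)=\ell(\bar Z(T,\varphi))$. Let $H$ be the Heisenberg group of elements $\mathsf n(\mathsf b)\mathsf m(\mathsf a)$ with
$$\mathsf b_{gg}=0,\qquad\mathsf a=\begin{pmatrix}1_{g-1}&\alpha\\0&1\end{pmatrix}.$$
It is normalized by $\mathrm{Mp}_2$.

**Proposition 7.1.** *For each $\varphi\in S_g$, we have $|z(T,\varphi)|\ll(1+\operatorname{tr}T)^A$ for $T\ge0$.*

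*Proof.* Let $\Phi$ be the finite orbit of $\varphi$ under $\mathrm{Mp}_{2g}(\mathbb Z)$. We prove the bound for all $\varphi\in\Phi$, by induction on $g$. The relevant $T$ have bounded denominators, and we may replace $T$ by any $GL_g(\mathbb Z)$-equivalent matrix.

A singular $T$ is equivalent to $\operatorname{diag}(T_0,0)$ with $\operatorname{tr}T_0\ll\operatorname{tr}T$. Moreover
$$\bar Z(\operatorname{diag}(T_0,0),\varphi)=c_1(\mathcal L^\vee)\,\bar Z(T_0,\varphi(\cdot,0)).$$
So the bound holds for singular $T$ by induction, and trivially so when $g=1$.

Now let $T>0$ be Minkowski reduced, with diagonal $m_1\le\dots\le m_g$, and put $M=2+m_g$. Then
$$M\ll\det T,\qquad m_1\cdots m_{g-1}\ll(\det T)^{1-1/g}.\tag{7.1}$$

*Step 1: a finite family of modular functions.* Let $H_N\subset H(\mathbb Q)$ be generated by $H(\mathbb Z)$ and the $\mathrm{Mp}_2(\mathbb Z)$-conjugates of the elements $\mathsf n(\mathsf b)\in H(\mathbb Q)$ with $N\mathsf b$ integral. It contains $H(\mathbb Z)$ with finite index. So $\Psi=H_N\Phi$ is a finite set, stable under $\mathrm{Mp}_2(\mathbb Z)$. Each $\phi\in\Psi$ has the form $\mathsf n(\mathsf b)\mathsf m(\mathsf a)\varphi'$ with $\varphi'\in\Phi$ and $\alpha\in[0,1]^{g-1}$.

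For $\phi\in\Psi$, let $\widehat f_\phi$ be $\ell$ applied to the series of Corollary 6.2, with $y_i=1/m_i$. Its holomorphic part is
$$f_\phi(\tau)=\sum_{T':\ T'_{ii}=m_i\ (i<g)}z(T',\phi)\,e^{2\pi iT'_{gg}\tau}.$$
By (4.6) and Lemma 4.3(1), the non-holomorphic part converges absolutely, so $f_\phi$ converges. The same estimates give, for $w=\operatorname{Im}\tau$,
$$|\widehat f_\phi(\tau)-f_\phi(\tau)|\ll(M+w+w^{-1})^A.\tag{7.2}$$
All constants here and below are independent of $T$ and $N$.

Put
$$\mathcal H(w)=\max_{\phi\in\Psi}\ \sup_{\operatorname{Im}\tau=w}|f_\phi(\tau)|.$$
The exponents of $f_\phi$ are nonnegative, so $\mathcal H$ is nonincreasing.

Take $N$ so large that the finitely many $T'\ge0$ that can occur with the same diagonal as $T$ define distinct characters $\mathsf b\mapsto e^{2\pi i\operatorname{tr}\mathsf bT'}$. Averaging over $\mathsf b$ then isolates $T$. Thus
$$|z(T,\varphi)|\le e^{2\pi}\mathcal H(1/M).\tag{7.3}$$

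*Step 2: a uniform Sturm bound.* Put $w_1=\sqrt3/2$. A point with imaginary part $w\le1/2$ can be moved by $SL_2(\mathbb Z)$ to one with imaginary part in $[w_1,1/w]$. Modularity of the $\widehat f_\phi$ and (7.2) give
$$\mathcal H(w)\le w^{-\kappa}\mathcal H(w_1)+O((M/w)^A).\tag{7.4}$$

Fix $c_0$ with $2^\kappa e^{-2\pi c_0(w_1-1/2)}\le1/2$. Let $\mathcal S$ be the maximum, over $\phi\in\Psi$, of the sum of the absolute values of the coefficients of $f_\phi$ with exponent at most $c_0$. Apply the maximum principle to the remaining tail of $f_\phi$. This gives
$$\mathcal H(w_1)\le\mathcal S+e^{-2\pi c_0(w_1-1/2)}\big(\mathcal H(1/2)+\mathcal S\big).$$
Together with (7.4) at $w=1/2$, we obtain $\mathcal H(w_1)\ll\mathcal S+M^A$. Then (7.3) and (7.4) give
$$|z(T,\varphi)|\ll M^A(1+\mathcal S).\tag{7.5}$$

*Step 3: recursion.* The quantity $\mathcal S$ is at most a sum of terms $|z(T_1,\varphi')|$, where $\varphi'\in\Phi$ and $T_1=\mathsf a^tT'\mathsf a$. Here $T'\ge0$, $T'_{ii}=m_i$ for $i<g$, and $T'_{gg}\le c_0$.

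The entries of $T_1$ are $O(M)$ and have bounded denominators. So there are $O(M^A)$ terms, and the singular ones contribute $O(M^A)$. For the others, Hadamard's inequality and (7.1) give
$$\det T_1\le c_0m_1\cdots m_{g-1}\ll(\det T)^{1-1/g}.$$

Let $\mathcal M(u)$ be $1$ plus the maximum of $|z(T,\varphi)|$ over $\varphi\in\Phi$ and $T>0$ with $\det T\le u$. It is finite by reduction theory. By (7.5),
$$\mathcal M(u)\ll u^A\mathcal M(Cu^{1-1/g}).$$
So $\mathcal M(u)\le u^{A+1}\mathcal M(u^{1-1/(2g)})$ for large $u$. Iterating gives $\mathcal M(u)\ll u^{2g(A+1)}$. ∎

**Proof of Theorem A.** It remains to prove (2). By Proposition 7.1 and §4.3, the series $\ell(\widehat\Theta_g(\tau,\varphi))$ converges absolutely to a smooth function on $\mathbb H_g$. It satisfies the transformation law for all $\mathsf n(\mathsf b)$ by definition, and for all $\mathsf m(\mathsf a)$ by Lemma 4.3(1).

Let $\gamma\in\mathrm{Mp}_2(\mathbb Q)$. By Corollary 6.2, the law for $\gamma$ holds at every diagonal point $\tau_0$, for every $\varphi$. Let $P'=GL_{g-1}^+\ltimes H$, a subgroup of the Siegel parabolic normalized by $\gamma$. For $p\in P'(\mathbb Q)$, the identity $\gamma p=(\gamma p\gamma^{-1})\gamma$ shows that the law for $\gamma$ holds at $p\tau_0$.

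The points $p\tau_0$ are dense in $\mathbb H_g$, because $P'(\mathbb R)$ can move any point to the diagonal. By continuity, the law for $\gamma$ holds everywhere. The elements $\mathsf n(\mathsf b)$, $\mathsf m(\mathsf a)$ and $\gamma$ generate $\mathrm{Mp}_{2g}(\mathbb Q)$, so $\ell(\widehat\Theta_g)$ is modular.

If $\ell$ vanishes on $\mathfrak B$, then $\ell(\widehat\Theta_g(\cdot,\varphi))=\sum_{T\ge0}z(T,\varphi)q^T$ is a holomorphic Siegel modular form whose weight and level do not depend on $\ell$. Such forms make up a finite-dimensional space. Hence, for fixed $\varphi$, the classes $\bar Z(T,\varphi)$ span a finite-dimensional space modulo $\mathfrak B_{\mathbb C}$. So $\widehat\Theta_g(\cdot,\varphi)$ takes values in a finite-dimensional space, and convergence and modularity for every $\ell$ give (2). ∎

**Proof of Theorem B.** Choose a $\mathbb Q$-linear projection $\mathrm{pr}:\mathrm{CH}^g(\bar X)_{\mathbb Q}\to\mathfrak B$, and boundary cycles $Y_i$ whose classes form a basis of $\mathfrak B$. Define the $a_i$ by
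$$\sum_ia_i(T,\varphi)[Y_i]=-\mathrm{pr}\,\bar Z(T,\varphi).$$
The map $1-\mathrm{pr}$ kills every $R(T,y,\varphi)$. So the series in Theorem B equals $(1-\mathrm{pr})\widehat\Theta_g$. It is holomorphic, and it is modular by Theorem A. ∎
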